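\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathscr A}
\newcommand{\sP}{\mathscr P}
\newcommand{\sT}{\mathscr T}
\newcommand{\sM}{\mathscr M}
\newcommand{\sC}{\mathscr C}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\Z}{\mathsf Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\SL}{\mathfrak{sl}}
\newcommand{\Hol}{\mathrm{Holant}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\End}{End}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }

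\title{Boolean Holant problems in odd characteristic:\\ A dichotomy via copying}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify Boolean Holant problems over all finite fields of odd characteristic $p$, and in particular modulo every odd prime. For every finite set of signatures, not necessarily symmetric and with no auxiliary signatures assumed, the problem is either polynomial-time solvable or $\#_p$P-hard. The criterion is decidable. Polynomial interpolation, on which the classification over the complex numbers rests, is not available in this setting. We replace it by a structure theorem: outside two elementary families, gadgets can always copy either the value of an edge or the Bell label of a pair of edges.

\medskip\noindent\emph{Keywords:} Holant problems, Modular counting, Finite fields, Dichotomy theorems
\end{abstract}

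\section{Introduction}

The difficulty of a counting problem can depend on the modulus in which the answer is wanted. The parity of the number of perfect matchings is given by a determinant, while Valiant showed in 1979 that the same count is hard modulo $3$~\cite{Val79}. In 2006 he found a stranger example. The satisfying assignments of a planar read-twice monotone 3CNF formula can be counted modulo $7$ in polynomial time, although counting them modulo $2$ is hard~\cite{Val06}. He called such algorithms \emph{accidental}. Both examples are Holant problems, and they raise the question of which Holant problems are easy modulo a prime. Guo, Lu and Valiant answered it for the prime $2$ and symmetric Boolean signatures~\cite{GLV}.

In this paper, we answer it on general graphs for every odd prime and arbitrary Boolean signatures. The result also covers weights in extension fields.

We now define the problem. Let $k$ be a finite field of odd characteristic $p$, with algebraic closure $K$. We may assume that $k$ contains a square root $\ii$ of $-1$. A \emph{signature} of arity $n$ is a map $\{0,1\}^n\to K$. Let $\F$ be a finite set of $k$-valued signatures. A \emph{network} $N$ over $\F$ is a multigraph in which each vertex $v$ carries a signature $f_v\in\F$ and an ordering of its edge ends. The problem $\Hol(\F)$ asks for
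\[
Z(N)=\sum_{x\in\{0,1\}^{E(N)}}\ \prod_v f_v(x|_v)\in k .
\]
It is \emph{$\#_p$P-hard} if computing any \#P function modulo $p$ reduces to it by a polynomial-time Turing reduction.

Equivalently, a signature is a tensor in $V^{\otimes n}$, where $V=K^2$, and each edge is contracted by the standard symmetric form $\langle\cdot,\cdot\rangle$. In an orthonormal basis an edge forces its two ends to be equal. In an \emph{isotropic basis}, where $\langle e_0,e_0\rangle=\langle e_1,e_1\rangle=0$ and $\langle e_0,e_1\rangle=1$, it forces them to be opposite.

\begin{example}
If each signature is the indicator of the strings of weight one, then $Z(N)$ is the number of perfect matchings modulo $p$.
\end{example}

\begin{example}\label{ex:eo}
If each signature is, in an isotropic basis, the indicator of the strings of half weight, then $Z(N)$ is the number of Eulerian orientations modulo $p$. Arbitrary weights on these strings give the \#EO problems of~\cite{CFS}.
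\end{example}

Over the complex numbers the classification is now complete. Dichotomies for symmetric signatures~\cite{CGW}, for nonnegative signatures~\cite{LW}, for signatures with pinning~\cite{Backens}, for real signatures~\cite{SC} and for \#EO~\cite{MWX,GSS} led to the full Boolean dichotomy of Liu, Meng and Wang~\cite{LMW}. Zhou has extended it to every finite domain~\cite{Zhou}. These proofs use interpolation and positivity, and neither survives in a fixed finite field. For modular counting, besides~\cite{GLV}, there are dichotomies for Boolean \#CSP without and with weights~\cite{Faben,GHLX} and for graph homomorphisms~\cite{BK}. In those problems a variable can be copied freely. We know of no earlier classification in odd characteristic for Holant problems without auxiliary signatures, even in the symmetric case.

To state the result, we first remove the entries that never contribute.

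\begin{definition}[Balanced]
Write all signatures in an isotropic basis. A string in the support of a signature of arity $n$ is \emph{heavy} if its weight exceeds $n/2$, and \emph{light} if its weight is below $n/2$. A set of signatures is \emph{balanced} if both kinds of string occur in it, or neither does. If $\F$ is balanced, let $\F^\flat=\F$. Otherwise obtain $\F^\flat$ by setting all values on heavy or light strings to zero.
\end{definition}

Each edge has exactly one end equal to $1$, so a term that uses a heavy string also uses a light one, and conversely. Hence $\F$ and the balanced set $\F^\flat$ give every network the same value.

\begin{definition}[Basic classes]
The class $\sT$ consists of the tensor products of signatures of arity at most two. For a nonzero isotropic vector $t$, the class $\sM_t$ consists of the tensor products of signatures that are supported on strings of weight at most one in a basis $(b_0,b_1)$ with $b_0=t$. The choice of $b_1$ does not matter.

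The class $\sA$ consists of the functions that equal $c\,\ii^{Q(x)}$ on an affine subspace of $\mathbb F_2^n$ and vanish elsewhere, where $Q$ is an integer quadratic polynomial with even cross terms. The class $\sP$ consists of the pointwise products of unary functions, binary equalities and binary disequalities.
\end{definition}

\begin{definition}[Globally affine, globally product-type]
Let $(b_0,b_1)$ be a basis of $V$ with dual basis $(b_0^*,b_1^*)$, and let $N$ be a network with directed edges. For $x\in\{0,1\}^{E(N)}$, contract the tail of each edge $e$ with $b_{x_e}$ and its head with $b^*_{x_e}$, and let $w_N(x)$ be the product of the resulting vertex values. Thus $Z(N)=\sum_xw_N(x)$. A set of signatures is \emph{globally affine} if, for some basis, $w_N\in\sA$ for all directed networks $N$ over it. \emph{Globally product-type} sets are defined in the same way with $\sP$.
\end{definition}

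\begin{theorem}\label{thm:easy}
$\Hol(\F)$ is polynomial-time solvable if $\F^\flat$ is contained in $\sT$, $\sM_{e_0}$ or $\sM_{e_1}$, or is globally affine, or is globally product-type.
\end{theorem}

\begin{theorem}\label{thm:hard}
In all other cases, $\Hol(\F)$ is $\#_p$P-hard.
\end{theorem}

The criterion is decidable (Remark~\ref{rem:dec}). The main work is to show that gadgets can copy. A \emph{clone} is a set of signatures that contains the plain edge and is closed under scalar multiples and gadget constructions. Given a basis of $V$ with coordinate projections $E_0,E_1$, and given the Pauli matrices $\X,\Y,\Z$ of an orthonormal basis, put
\[
D=E_0\otimes E_0+E_1\otimes E_1,\qquad
\Pi=1^{\otimes4}+\X^{\otimes4}+\Y^{\otimes4}+\Z^{\otimes4}.
\]
These are signatures of arity $4$ and $8$.

\begin{theorem}\label{thm:char}
Let $\G$ be a balanced clone that is closed under tensor factors, and whose members are scalar multiples of signatures over one finite field of odd characteristic. Then $\G$ is contained in $\sT$, $\sM_{e_0}$ or $\sM_{e_1}$, or it contains $D$ for some basis, or it contains $\Pi$ for some orthonormal basis.
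\end{theorem}

With $D$ we can read off all the edges of a network, which turns each $w_N$ into a \#CSP constraint. The case of $\Pi$ is handled similarly. As a result, the only hardness theorem we need is Faben's~\cite{Faben}. In proving Theorem~\ref{thm:char} we sort clones by their group of binary signatures, as Xia does over $\mathbb C$~\cite{Xia}. The exceptional signature $\Pi$ is the one that Shao and Cai found in the real case~\cite{SC}. Characteristic two, prime power moduli and planar networks are outside the scope of this paper. So are larger domains, where modular \#CSP is itself not fully classified~\cite{KB}.

Section~\ref{sec:pre} collects definitions and basic facts. Section~\ref{sec:alg} gives the algorithm (Theorem~\ref{thm:easy}), Section~\ref{sec:char} characterizes clones (Theorem~\ref{thm:char}), and Section~\ref{sec:hard} proves hardness (Theorem~\ref{thm:hard}).

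\section{Preliminaries}\label{sec:pre}

\subsection{Definitions and notations}

The positions of a signature are its \emph{legs}. Joining two of them by an edge is a \emph{loop}. The smallest clone containing $\F$ is denoted by $\langle\F\rangle$. We often identify proportional nonzero signatures. A basis is \emph{self-dual} if it is orthonormal or isotropic. A \emph{generalized equality} is a signature of arity at least three whose support consists of two complementary strings. We write $\delta_\alpha$ for the indicator of a point $\alpha$, and $\mu_m$ for the group of $m$-th roots of unity, where $p\nmid m$.

Through the form, a binary signature is an operator on $V$. An ordered pair of legs viewed in this way is a \emph{wire}. The plain edge is the identity $1$, reversing a wire is the transposition $\tau$, and closing a wire takes the trace. A split of the legs of a quaternary signature into two pairs gives a \emph{flattening}. It is a linear map from binary signatures to binary signatures, that is, an operator on $V\otimes V$.

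Every square matrix $T$ over $K$ has its entries in a finite field. So it has an idempotent power $T^\infty$, and if it is invertible then $T^{-1}$ is a power of $T$. Clones are therefore closed under these two operations.

\subsection{Affine functions}

The class $\sA$ is closed under products and under summing out variables, and the sum of $\ii^{Q(x)}$ over all $x$ can be computed in polynomial time~\cite{CLX,CC}. These facts rest on identities over $\mathbb Z[\ii]$, so they hold in $K$.

Let $f$ have affine support. For a direction $v$ of the support, put $\Delta_vf(x)=f(x+v)/f(x)$. Then
\begin{equation}\label{eq:diff}
f\in\sA\iff \Delta_u\Delta_vf=\pm1\text{ and }\Delta_u\Delta_v\Delta_wf=1\text{ for all }u,v,w.
\end{equation}
Indeed, in free coordinates the right side says that $f=c\prod t_j^{x_j}\prod(\pm1)^{x_jx_l}$, and taking $u=v$ gives $t_j^2=\pm1$.

\subsection{Balanced clones}

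The next lemma uses the three-equation argument that Shao and Tang give for arrow reversal symmetry~\cite{ST}.

\begin{lemma}\label{lem:loops}
Write a signature $f$ of arity $n$ in an isotropic basis.
\begin{enumerate}
\item[(a)] If $n\ge3$ and all loops of $f$ vanish, then $f=a\,e_0^{\otimes n}+b\,e_1^{\otimes n}$.
\item[(b)] If $n$ is even and every way of joining all legs in pairs gives $0$, then $f(\bar x)=-f(x)$ for all $x$ of half weight.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A nonconstant string is nonconstant on some three positions. Rearranging these three bits gives three strings $\alpha,\beta,\gamma$. The sums $f(\alpha)+f(\beta)$, $f(\beta)+f(\gamma)$ and $f(\gamma)+f(\alpha)$ are entries of loops. They vanish, so all three values vanish because $p$ is odd.

(b) Let $g(x)=f(x)+f(\bar x)$ on strings of half weight, and $g(x)=0$ elsewhere. The claim is clear for $n\le2$. For $n\ge 4$, all loops of $g$ vanish by induction, so $g=0$ by (a).
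\end{proof}

The following nondegeneracy property is studied in characteristic zero by Cai and Young~\cite{CY}.

\begin{lemma}\label{lem:nondeg}
Let $h\ne0$ lie in the span of the $n$-ary members of a balanced clone. Then $\langle h,g\rangle\neq0$ for some $n$-ary member $g$.
\end{lemma}

\begin{proof}
Take a string in the support of $h$, in an isotropic basis. If it is heavy or light, then the clone has a member $h'$ with a string of the other kind. So some $s=h^{\otimes a}\otimes h'^{\otimes b}$ with $a\ge1$ has a nonzero entry at a string $y$ of half weight. By Lemma~\ref{lem:loops}(b), the legs of $s$ can be joined in pairs to give a nonzero value, unless $s(\bar y)=-s(y)$. In that case $s\otimes s$ takes equal nonzero values at $yy$ and $\bar y\bar y$, and we use $s\otimes s$ instead. Now expand all copies of $h$ but one as combinations of members of the clone. Some term is nonzero, and deleting the last copy of $h$ from it leaves $g$.
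\end{proof}

\begin{lemma}\label{lem:read}
Let $\F$ be balanced.
\begin{enumerate}
\item[(a)] With an oracle for $\Hol(\F)$, we can evaluate in polynomial time networks over $\F$ that also contain a bounded number of vertices with arbitrary fixed signatures.
\item[(b)] If $D$ or $\Pi$ is a tensor factor of a nonzero member of $\langle\F\rangle$, then it lies in $\langle\F\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Deleting the extra vertices leaves a gadget $h$ of bounded arity $n$. Fix gadgets $g_1,\dots,g_r$ that span the $n$-ary members of $\langle\F\rangle$. The oracle gives each $\langle h,g_j\rangle$, and these values determine $h$ by Lemma~\ref{lem:nondeg}.

(b) Let $h\in\{D,\Pi\}$ and $0\neq h\otimes g\in\langle\F\rangle$. The legs of $h$ can be joined in pairs to give $2$ or $16$, so $g\in\langle\F\rangle$. By Lemma~\ref{lem:nondeg}, some gadget contracts $g$ to a nonzero scalar. Apply it to $h\otimes g$.
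\end{proof}

\section{A support reduction algorithm}\label{sec:alg}

In the two global classes the individual signatures need not have affine support, and the difficulty is to find the support of $w_N$. For special \#EO problems this was done by a chain reaction in~\cite{ST}. For general \#EO it was done with an NP oracle in~\cite{MWX}, and by linear programming in~\cite{GSS}. We use the linear program of Guan, Shao and Shi, and analyze it through covers.

Fix a basis and a directed network $N$. Each vertex $v$ has a local factor of $w_N$. Introduce a variable $y_{v,\alpha}\ge0$ for each string $\alpha$ in the support of this factor. Require that $\sum_\alpha y_{v,\alpha}=1$, and that the two ends of each edge give the same probability to the value $1$. Let $S_v$ be the set of $\alpha$ such that $y_{v,\alpha}>0$ in some feasible solution.

\begin{lemma}\label{lem:lp}
Suppose that $w_{N'}$ has affine or empty support for every directed network $N'$. Then each $S_v$ is affine or empty, and $w_N(x)\ne0$ if and only if $x|_v\in S_v$ for all $v$.
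\end{lemma}

\begin{proof}
The second assertion holds because a point in the support of $w_N$ is an integral feasible solution.

An $m$-fold cover of $N$ has $m$ copies of each vertex and, for each edge, a bijection between the copies of its two ends. A rational feasible solution gives a cover with an assignment of nonzero weight: assign $\alpha$ to $my_{v,\alpha}$ copies of $v$, and match edge ends that carry equal bits. Conversely, averaging such an assignment gives a feasible solution.

Let $\alpha,\beta,\gamma\in S_v$, and take three covers with assignments in which they occur. In the product cover, the copies of a vertex are triples of copies. It carries all three assignments, and at some copy of $v$ they restrict to $\alpha,\beta,\gamma$. By hypothesis their sum has nonzero weight. Averaging it shows that $\alpha\oplus\beta\oplus\gamma\in S_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:easy}]
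Replace $\F$ by $\F^\flat$. The cases $\sT$ and $\sM_t$ are well known~\cite{CC}. Split each vertex into its factors. For $\sT$ only paths and cycles remain. For $\sM_t$, in an isotropic basis every edge supplies one $1$ and every vertex accepts at most one. So a component has value zero unless it has at most one cycle, and then it is easy to contract.

In the two global cases, direct the edges arbitrarily and compute the sets $S_v$ by linear programming. By Lemma~\ref{lem:lp}, Gaussian elimination finds the support of $w_N$. If it is nonempty, choose free variables for it among the edges. In these variables $w_N$ equals $c\,\ii^{Q}$ or a product of unary functions. Either expression can be recovered from the values at strings of weight at most two, and then summed in polynomial time.
\end{proof}

\section{Characterization of balanced clones}\label{sec:char}

Throughout this section $\G$ is as in Theorem~\ref{thm:char}. We say that $\G$ \emph{copies} if it contains $D$ for some basis. Let $U$ be the set of nonzero unary members of $\G$, and let $\Gamma$ be the set of invertible binary members, both taken up to scalars. Then $\Gamma$ is a finite subgroup of $\mathrm{PGL}_2(K)$ that is closed under transposition.

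The proof proceeds as follows. Section~\ref{sub:rank} obtains $D$ from flattenings of rank two. Section~\ref{sub:unary} settles the case $U\neq\emptyset$. Section~\ref{sub:bell} treats signatures that are diagonal in the Bell basis, by counting fixed points of involutions. Section~\ref{sub:four} uses this to show that, when $U=\emptyset$, every quaternary signature outside $\sT$ gives $D$. Section~\ref{sub:high} shows that the remaining case gives $\Pi$.

\subsection{Signatures of rank two}\label{sub:rank}

\begin{lemma}\label{lem:rank2}
Let $f\in\G$ be quaternary with a flattening $12|34$ of rank two, so that $f\in L\otimes L'$ for two-dimensional spaces $L,L'$ of binary signatures. Then $\G$ copies in each of the following cases.
\begin{enumerate}
\item[(a)] In some self-dual basis, $x_1\oplus x_2$ and $x_3\oplus x_4$ are constant on the support of $f$.
\item[(b)] Each of $L,L'$ has the form $\alpha\spn(1,\gamma)$ with $\alpha\in\Gamma$ and $\gamma$ diagonalizable.
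\end{enumerate}
It also copies if it contains a generalized equality in a self-dual basis.
\end{lemma}

\begin{proof}
(a) The form is nondegenerate on $L$ and $L'$. So joining two copies of $f$ along legs $3,4$ gives an operator that is invertible on $L$ and zero on the other parity class. Its idempotent power is $D$ or $E_0\otimes E_1+E_1\otimes E_0$. In the second case, passing a closed wire through the second wires of two copies gives $D$.

(b) After removing the factors $\alpha$, we have $f=\sum M_{xy}E_x\otimes E'_y$ with $M$ invertible. Passing a closed wire through the second wires of two copies gives $\sum(MM^T)_{xy}E_x\otimes E_y$. Chaining these in the same way gives all powers of $MM^T$, one of which is the identity.

Finally, join two copies of a generalized equality along all but two legs and apply (a).
\end{proof}

\subsection{Clones with a unary signature}\label{sub:unary}

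Let $f\notin\sT$ be ternary, with slices $f_0,f_1$ on one leg. Up to a change of basis on each leg, $f$ is the ternary equality (\emph{GHZ type}) or the indicator of weight one (\emph{W type}). The two cases occur when the quadratic form $\det(u_0f_0+u_1f_1)$ has distinct roots or a double root, respectively. This is the classification of $2\times2$ matrix pencils; see~\cite{DVC,Backens} for its use over $\mathbb C$. A leg is \emph{good} if contracting it with some $u\in U$ leaves an invertible binary signature.

\begin{lemma}\label{lem:ternary}
The clone $\G$ copies in each of the following cases.
\begin{enumerate}
\item[(a)] It contains $f$ of GHZ type, and either $f$ has a good leg or $|U|\ge2$.
\item[(b)] For some basis, it contains both the \emph{split} $b_0\mapsto b_0b_0$, $b_1\mapsto b_0b_1+b_1b_0$ and the \emph{merge} $b_0b_0\mapsto b_0$, $b_0b_1\mapsto b_1$, $b_1b_0\mapsto b_1$, $b_1b_1\mapsto0$.
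\end{enumerate}
\end{lemma}

\begin{proof}
(a) If a leg is good, join two copies of $f$ along it and apply Lemma~\ref{lem:rank2}(b). Otherwise write $f=\sum_xv^1_x\otimes v^2_x\otimes v^3_x$. For each $j$, every $u\in U$ is orthogonal to $v^j_0$ or $v^j_1$. So $|U|=2$, and $U$ is dual to each of the three bases. Contracting with $U$ and factoring shows that every $v^j_x$ lies in $U$. Hence $f$ is a generalized equality in a self-dual basis.

(b) Splitting, applying $\diag(1,w)$ and $\diag(1,w')$ to the two branches, and merging gives $\diag(1,w+w')$. So $\diag(1,-1)\in\G$. Now split each of two inputs, and merge one branch of each into each of two outputs, with the weight matrix $w=\left[\begin{smallmatrix}1&1\\-1&-1\end{smallmatrix}\right]$. The resulting operator fixes $b_0b_0$, acts as $w$ on $\spn(b_0b_1,b_1b_0)$, and multiplies $b_1b_1$ by the permanent $-2$. Since $w^2=0$, its idempotent power is $D$.
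\end{proof}

To reduce the arity we use the following expansion. If $f(\alpha)=1$, there are unique coefficients $\kappa_S$ such that
\[
\sum_Sf(\alpha\oplus S)\,y^S=\prod_{S\ne\emptyset}(1+\kappa_Sy^S)\qquad\text{in }K[y_1,\dots,y_n]/(y_1^2,\dots,y_n^2).
\]
Pinning $x_j$ to $\alpha_j$ deletes the factors with $j\in S$. The top coefficient $\kappa_{[n]}$ vanishes for a proper tensor product, and changing it changes only the value $f(\bar\alpha)$. Also $f\in\sT$ if and only if $\kappa_S=0$ for $|S|\ge3$ and the pairs $S$ with $\kappa_S\ne0$ are disjoint.

\begin{lemma}\label{lem:one}
If $|U|=1$ and $\G\not\subseteq\sT$, then $\G$ copies.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nondeg} the unary signature is not isotropic, so we may take it to be $b_0$ in an orthonormal basis. Every nonzero $f\in\G$ has $f(0)\ne0$. Otherwise, pinning the zeros of a minimal string in its support would give a power of $b_1$. Similarly $f$ vanishes on strings of weight one. Take $f\in\G\setminus\sT$ of least arity $n$, and expand it at $\alpha=0$.

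Let $n=3$. A loop shows that $f(111)=0$, so we may assume $\kappa_{12}\kappa_{13}\ne0$. If $\kappa_{23}\ne0$, then $f$ is of GHZ type with a good leg. Otherwise pinning gives $\diag(1,\kappa_{12})$ and $\diag(1,\kappa_{13})$. Their inverses turn $f$ into the split, whose transpose is the merge. In both cases Lemma~\ref{lem:ternary} applies.

Let $n\ge4$. By minimality $f=h+c\,\delta_{1\cdots1}$, where $c\ne0$ and $h=\prod(1+\kappa_{jl}y_jy_l)$ over disjoint pairs. If there are no pairs, $f$ is a generalized equality. Otherwise contract a pair, say $\{1,2\}$, with $\diag(1,\kappa_{12}^{-1})$. The result has value $2$ at $0$ and a nonzero top coefficient, so $n=4$ by minimality. Then $f$ is supported on $x_1=x_2$, $x_3=x_4$, with a $2\times2$ matrix of determinant $c$. Apply Lemma~\ref{lem:rank2}.
\end{proof}

\begin{lemma}\label{lem:W}
Let $|U|\ge2$, let $f\in\G$ be of W type, and suppose that $\G$ does not copy. Then $\G$ contains the multiplication of an algebra $K[t]/(t^2)$ on $V$, where $t\in U$ is isotropic, $\Gamma$ fixes the line $Kt$, and $f\in\sM_t$.
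\end{lemma}

\begin{proof}
All legs of $f$ are good. View $f$ as a map $V\times V\to V$, and choose $u,u'\in U$ such that $A=f(\cdot,u')$ and $B=f(u,\cdot)$ are invertible. Then $xy=f(A^{-1}x,B^{-1}y)$ is a multiplication with unit $f(u,u')$. Being of W type, this algebra is $K[t]/(t^2)$. Multiplication by $x_0+x_1t$ is the operator $x_0+x_1N$, where $N$ is nilpotent with image $Kt$.

Suppose that the $\Gamma$-orbit of $Kt$ has at least three lines. Take corresponding conjugates $N_1,N_2,N_3$ of $N$. After scaling and a change of basis they are
$\left[\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right]$,
$\left[\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right]$,
$\left[\begin{smallmatrix}1&-1\\1&-1\end{smallmatrix}\right]$.
A triangle realizes the signature $\tr(N_1^aN_2^bN_3^c)$, where $a,b,c\in\{0,1\}$. Its quadratic form is $-2u_0^2+2u_0u_1-u_1^2$, with discriminant $-4$, so it is of GHZ type. If the orbit has two lines, let $\gamma\in\Gamma$ exchange them. Then $\tr(N^a(\gamma N\gamma^{-1})^bN^c\gamma)$ has support $\{100,010,001,111\}$ and is again of GHZ type. Both cases contradict Lemma~\ref{lem:ternary}, so $\Gamma$ fixes $Kt$.

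Take $v\in U$ with $\langle v,t\rangle\ne0$. Then $\langle v,xy\rangle=\langle x,\beta y\rangle$ for some $\beta\in\Gamma$, and $x=y=t$ gives $\langle t,t\rangle=0$. So $x\mapsto x_0$ is a multiple of $\langle t,\cdot\rangle$. It is half the trace of multiplication by $x$, whence $t\in U$. The formula $xy=x_0y_0+(x_0y_1+x_1y_0)t$ now shows that the multiplication lies in $\sM_t$. So does $f$, since $\Gamma$ fixes $Kt$.
\end{proof}

\begin{lemma}\label{lem:arity}
Let $|U|\ge2$. Let $\sC$ be $\sT$, or $\sM_t$ with $t\in U$. If a signature $g\in\G\setminus\sC$ of least arity has arity $n\ge4$, then $\G$ copies.
\end{lemma}

\begin{proof}
Use a basis dual to two members of $U$, so that we can pin variables to $0$ and $1$. For $\sM_t$, let $t$ be one of the two, so that $b_0=t$. Identify a signature with the multilinear polynomial that has its entries as coefficients. Then $\sM_t$ consists of the products of polynomials of degree at most one in disjoint variables.

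\step{Claim 1:} Two members of $\sC$ of arity at least three that are nonzero at $\alpha$ cannot differ exactly at $\bar\alpha$.

If they did, their top coefficients at $\alpha$ would differ. This settles the case $\sT$. For $\sM_t$, let $h_1$ be one of the two that is nonzero at $\bar\alpha$. Each factor of $h_1$ contains complementary strings of weight at most one, so it has arity at most two. Thus $h_1$ has top coefficient zero, and it has at least two strings of weight at least two. The other signature has nonzero top coefficient, so it is a single factor and has no such string. The two therefore differ in two places.

\step{Claim 2:} $g$ is a generalized equality, or $n=4$ and $g$ has a flattening $12|34$ of rank two with $x_1\oplus x_2$ and $x_3\oplus x_4$ constant on its support.

Expand $g$ at an inclusion-maximal string $\alpha$ of its support. At such a string, membership in $\sM_t$ means the following. Every $S$ with $\kappa_S\ne0$ is $\{j\}$ or $\{j,l\}$ with $\alpha_j=1$ and $\alpha_l=0$, and no such $l$ lies in two of these pairs. For either class, every condition except $\kappa_{[n]}=0$ can be checked after pinning one variable. So $g=h+c\,\delta_{\bar\alpha}$ with $h\in\sC$ and $c\ne0$.

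If $h$ had a string at distance $d$ from $\alpha$ with $1\le d\le n-3$, then pinning those $d$ variables to agree with $\bar\alpha$ would contradict Claim 1. So all $\kappa_j$ vanish, and pairs occur only if $n=4$. If the pairs are disjoint, we are done. Otherwise $\sC=\sM_t$, and we may assume that $\alpha=100\alpha_4$ and $\kappa_{12}\kappa_{13}\ne0$. According to the value of $\alpha_4$, pinning $x_1$ to $0$ gives
\[
\kappa_{12}x_2+\kappa_{13}x_3+\kappa_{14}x_4+c\,x_2x_3x_4\qquad\text{or}\qquad(\kappa_{12}x_2+\kappa_{13}x_3)x_4+c\,x_2x_3 .
\]
Neither lies in $\sM_t$. This proves Claim 2.

\medskip
Pinning $g$ now shows that $b_0,b_1\in U$. If $|U|=2$, the basis is self-dual after scaling, and Lemma~\ref{lem:rank2} applies. Otherwise contract all but three legs with a third member of $U$. The result is of GHZ type, and Lemma~\ref{lem:ternary} applies.
\end{proof}

\begin{lemma}\label{lem:unary}
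If $U\neq\emptyset$, then $\G$ copies or is contained in $\sT$, $\sM_{e_0}$ or $\sM_{e_1}$.
\end{lemma}

\begin{proof}
Suppose that $\G$ does not copy and $\G\not\subseteq\sT$. By Lemmas~\ref{lem:one}, \ref{lem:arity} and~\ref{lem:ternary}, we have $|U|\ge2$ and $\G$ has a member of W type. Let $t$ be given by Lemma~\ref{lem:W}. Since $\Gamma$ fixes $Kt$, all members of arity at most two lie in $\sM_t$.

If $\G\not\subseteq\sM_t$, the same lemmas give a member of W type outside $\sM_t$. It yields a second algebra, whose nilpotent element $t'$ spans the other isotropic line. Then $\Gamma$ is diagonal in the basis $(t',t)$. Multiplication by $t'\in U$ in the first algebra lies in $\Gamma$ and has a single eigenvalue, so $t'$ is a multiple of the unit. Likewise $t$ is a multiple of the unit of the second algebra. With $b_0=t'$ and $b_1=t$, the first multiplication is the merge and the transpose of the second is the split. This contradicts Lemma~\ref{lem:ternary}(b).
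\end{proof}

\subsection{Bell-diagonal signatures}\label{sub:bell}

Index the Pauli matrices $1,\X,\Y,\Z$ of an orthonormal basis by the group $G=\{0,\X,\Y,\Z\}\cong\mathbb F_2^2$. Let $\chi_a(b)=\pm1$ record whether two of them commute. A quaternary signature is \emph{Bell-diagonal} if a flattening has the four Pauli matrices as eigenvectors. Equivalently, it is fixed by $\X^{\otimes4}$ and $\Z^{\otimes4}$. In any self-dual basis, the bit flip and $\diag(1,-1)$ generate such a Pauli group. So a signature that is supported on even weights and invariant under complementation, in any self-dual basis, is Bell-diagonal.

A Bell-diagonal signature is given by its eigenvalue function $\lambda=(\lambda_0,\lambda_\X,\lambda_\Y,\lambda_\Z)$. Composition multiplies these functions. Exchanging two legs from opposite sides gives the map $x\mapsto\sum_P\lambda_PPxP^{-1}$, so it replaces $\lambda$ by its Fourier transform $\hat\lambda_a=\sum_b\chi_a(b)\lambda_b$. Exchanging the two legs on one side multiplies $\lambda$ by $\sigma=(1,1,-1,1)$. The nonzero functions that give members of $\sT$ are, up to scalars, the $\delta_a$ and the $\pm1$-valued functions $\chi_a$ and $\sigma\chi_a$.

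\begin{lemma}\label{lem:bell}
If $\G$ contains a Bell-diagonal signature outside $\sT$, then $\G$ copies.
\end{lemma}

\begin{proof}
Suppose that $\G$ does not copy. Let $\cS$ be the finite set of nonzero eigenvalue functions of members of $\G$, up to scalars. It contains $1$, $\delta_0$ and $\sigma$. Two Pauli matrices span a parity class in a self-dual basis. So by Lemma~\ref{lem:rank2}(a), no member of $\cS$ has support of size two. If $\chi_a\in\cS$, then the Fourier transform shows that $\cS$ is closed under translation by $a$.

\step{Claim 1:} No member of $\cS$ has support of size three.

Otherwise some $1-\delta_a$ lies in $\cS$. The square of its transform is $(9,1,1,1)$. If $p=3$, this is $1-\delta_0$, and the transform of $\sigma(1-\delta_0)$ is $(1,1,-3,1)=1-\delta_\Y$. Their product has support of size two, a contradiction.

Let $p>3$. Let $R$ be the set of $t\in K\cup\{\infty\}$ with $(t,1,1,1)\in\cS$, where $\infty$ stands for $\delta_0$. Then $R\setminus\{0,\infty\}$ is a group $\mu_m$ containing $9$. The transform acts on $R$ as the involution $t\mapsto(t+3)/(t-1)$. It exchanges $0$ and $-3$, and its fixed points are $3$ and $-1$.

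Suppose that $-1\notin R$. Then $m$ is odd, so exactly one of $\pm3$ lies in $R$. Counting elements, $|R|$ is odd if and only if $0\in R$, that is, $-3\in R$. Counting fixed points, $|R|$ is odd if and only if $3\in R$. This is a contradiction. So $-1\in R$, and $\chi_\Y=-\sigma\cdot(-1,1,1,1)\in\cS$. But then $(1-\delta_a)(1-\delta_{a+\Y})\in\cS$ has support of size two. This proves Claim 1.

\medskip
Let $\Lambda$ be the group of members of $\cS$ with full support. By Claim 1, if $\lambda\in\Lambda$ and $\hat\lambda$ has a zero, then $\lambda$ is a character. It remains to show that every $\lambda\in\Lambda$ is $\pm1$-valued up to a scalar.

\step{Claim 2:} This holds if $\chi_a\in\Lambda$ for some $a\ne0$.

Write $G=\{0,a,b,c\}$. For $\lambda\in\Lambda$, the function $x\mapsto\lambda_x\lambda_{x+a}$ is invariant under translation by $a$, so it is a character. Thus $\lambda_0\lambda_a=\pm\lambda_b\lambda_c$. Multiplying by $\sigma$ if necessary, assume that the sign is negative. Then $\lambda$ is not a character, so $\hat\lambda\in\Lambda$. We have
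\[
\hat\lambda_0\hat\lambda_a=s+2d,\qquad\hat\lambda_b\hat\lambda_c=s-2d,
\]
where $s=\lambda_0^2+\lambda_a^2-\lambda_b^2-\lambda_c^2$ and $d=\lambda_0\lambda_a-\lambda_b\lambda_c\ne0$. These two products agree up to sign, so $s=0$. Hence $\{\lambda_0^2,\lambda_a^2\}=\{\lambda_b^2,\lambda_c^2\}$, say $\lambda_b=\pm\lambda_0$ and $\lambda_c=\mp\lambda_a$. Then $\sigma\lambda$ is an eigenfunction of translation by $b$, so it is a character.

\step{Claim 3:} If $\Lambda$ contains no nontrivial character, then $\Lambda=\{1,\sigma\}$.

Now $\cS=\Lambda\cup\{\delta_0\}$, and multiplication by $\sigma$ is an involution of $\cS$ whose only fixed point is $\delta_0$. Let $\rho=\chi_\Y$, and let $\mathbb E$ denote the average over $G$. Fix $\lambda\in\Lambda\setminus\{1\}$. Conjugating by the transform, and then by $\lambda$, gives the involutions
\[
r(v)=v-2\,\mathbb E(v\rho)\,\rho,\qquad r'(v)=v-2\,\mathbb E(v\rho/\lambda)\,\lambda\rho .
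\]
Their only fixed points in $\cS$ are $1$ and $\lambda$, respectively. Since $\cS$ is finite, the path that starts at $1$ and applies $r'$ and $r$ alternately ends at $\lambda$. So some word in $r,r'$ sends the vector $1$ to $\kappa\lambda$ with $\kappa\neq0$, and hence $\kappa\lambda-1=(\alpha+\beta\lambda)\rho$ for some scalars $\alpha,\beta$.

If $\lambda_0\ne\lambda_\Y$, this forces $\alpha=-1$, $\beta=\kappa$ and $\lambda_\X=\lambda_\Z=1/\kappa$. If $\lambda_0=\lambda_\Y$, the same argument for $\sigma\lambda$ gives $\lambda_\X=\lambda_\Z$, and then $\hat\lambda_\X=0$, which is impossible. So every $\lambda\neq1$ in $\Lambda$ can be scaled to $(x,1,y,1)$ with $x\ne y$, and then $\kappa=1$.

Put $m=\mathbb E\lambda$, $m'=\mathbb E\lambda^{-1}$, $u=\mathbb E(v\rho)$ and $u'=\mathbb E(v\rho/\lambda)$. The map $r$ sends $(u,u')$ to $(-u,u'-2m'u)$, and $r'$ sends it to $(u-2mu',-u')$. Both preserve $m'u^2-2mm'uu'+mu'^2$. Evaluating at $v=1$ and $v=\lambda$ gives $m(m'-1)^2=m'(m-1)^2$, that is, $(m-m')(mm'-1)=0$. The equation $m=m'$ means $(x+y)(xy-1)=0$, and $x+y=0$ forces $\sigma\lambda=1$. Expanding $mm'=1$, we find that every $\lambda\notin\{1,\sigma\}$ satisfies $xy=1$ or
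\begin{equation}\label{eq:curve}
\frac xy+\frac yx+2\Big(x+\frac1x\Big)+2\Big(y+\frac1y\Big)=10 .
\end{equation}

The elements with $xy=1$ form a subgroup, whose values $x$ form a group $\mu_l$. Here $l$ is odd, because $x=y=-1$ is excluded. For a nontrivial element $\lambda$ of this subgroup, \eqref{eq:curve} applies to $\sigma\lambda$ and gives $x^2+x^{-2}=-10$. This leaves at most two values of $x^2$, so $l=3$ and $-1=-10$. Then $p=3$ divides $l$, which is impossible. So the subgroup is trivial.

Suppose that some $\lambda\notin\{1,\sigma\}$ exists. Adding \eqref{eq:curve} for $\lambda$ and for $\sigma\lambda$ gives $x+1/x=5$. If $\lambda^2\notin\{1,\sigma\}$, then also $23=x^2+x^{-2}=5$, so $p=3$ and $x=1$. Otherwise $x^2=1$. Thus $x=\pm1$ is a double root of $x+1/x=5$, and it is the same for all such $\lambda$. In particular it is the same for
\[
\hat\lambda\propto\Big(\frac{x+y+2}{x-y},\ 1,\ \frac{x+y-2}{x-y},\ 1\Big).
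\]
If $x=1$, this gives $y=-1$, so $\lambda=\sigma$. If $x=-1$, then $p=7$ and $\lambda^2\in\{1,\sigma\}$. As $\lambda$ is not $\pm1$-valued, $y^2=-1$. The same holds for $\hat\lambda$, so $(y-3)^2=-(y+1)^2$, which gives $y=2$. But $2^2\ne-1$ in characteristic $7$. This proves Claim 3 and the lemma.
\end{proof}

\subsection{Quaternary signatures}\label{sub:four}

For the rest of Section~\ref{sec:char} assume that $U=\emptyset$. Then every nonzero binary member of $\G$ lies in $\Gamma$, so every flattening of a quaternary member maps $\Gamma$ into $\Gamma\cup\{0\}$.

By Dickson's theorem~\cite{Dickson,Faber}, a finite subgroup of $\mathrm{PGL}_2(K)$ either fixes a line and contains a nontrivial unipotent element, or is conjugate to one of the following, where $q$ is a power of $p$:
\begin{itemize}
\item a cyclic or dihedral group of order prime to $p$, including the Klein group $K_4$;
\item $A_4$, $S_4$ or $A_5$ of order prime to $p$, $A_5$ with $p=3$, $\mathrm{PSL}_2(q)$, or $\mathrm{PGL}_2(q)$.
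\end{itemize}
We call the groups in the second item \emph{primitive}. They all contain $A_4$, whose elements of order three span $\End V$. The case of a fixed line and a unipotent element $1+N$ does not occur for $\Gamma$. Indeed, $N$ would lie in the span of $\Gamma$ and be orthogonal to $\Gamma$, contrary to Lemma~\ref{lem:nondeg}.

\begin{lemma}\label{lem:mobius}
Let $M=\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]$ map each vector $(x,1)$ with $x\in\mu_m$ to a multiple, possibly zero, of such a vector.
\begin{enumerate}
\item[(a)] If $M$ is invertible, $m\ge3$ and $p\nmid\binom m2$, then $M$ is monomial.
\item[(b)] If $M^T$ has the same property, then $a^m=d^m$ and $b^m=c^m$. If $m=2$, then also $ab=cd$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $(ax+b)^m-(cx+d)^m$ is a constant multiple of $x^m-1$. For (a), the coefficients of $x$ and $x^2$ give $ab^{m-1}=cd^{m-1}$ and $a^2b^{m-2}=c^2d^{m-2}$. If all entries were nonzero, $M$ would be singular. So $ab=cd=0$.

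For (b), the case $m=1$ follows from $a+b=c+d$ and $a+c=b+d$. For $m\ge2$, the coefficients of $x$ and $x^{m-1}$ give $(ab)^m=(cd)^m$, and they give $ab=cd$ when $m=2$. The extreme coefficients give $a^m+b^m=c^m+d^m$. So $\{a^m,b^m\}=\{c^m,d^m\}$ as multisets, and likewise $\{a^m,c^m\}=\{b^m,d^m\}$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:prim}
If $\Gamma$ is primitive and $f\in\G\setminus\sT$ is quaternary, then $\G$ copies.
\end{lemma}

\begin{proof}
Let $T$ be a flattening of $f$. Its rank is at least two.

\step{Case 1: $T$ has rank two.} The spaces $L,L'$ are spanned by members of $\Gamma$, so we may assume that both contain $1$. Lemma~\ref{lem:rank2}(b) applies unless one of them is $\spn(1,N)$ with $N^2=0$. We show that this is impossible. If the other space is diagonalizable, join two copies of $f$ by a closed wire on that side. So we may assume that $f\in\spn(1,N)\otimes\spn(1,N')$ has rank two, with $N$ and $N'$ nilpotent. Both partial traces of $f$ are nonzero, so they lie in $\Gamma$. Multiplying by their inverses gives $1+\kappa N\otimes N'$ with $\kappa\ne0$.

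Choose a $\Gamma$-conjugate $\tilde N$ of $N$ with $z=\tr(N'\tilde N)/2\ne0$. Composing the operators with parameters $\kappa$ and $\kappa'$ gives the parameter $\kappa+\kappa'$. Chaining $1+\kappa N\otimes N'$ and $1+\kappa'\tilde N\otimes N'$ by a closed wire gives the parameter $z\kappa\kappa'$. So the available values of $z\kappa$ form a field, which contains $-1/2$. For this value, joining the two wires in series gives the nonzero singular operator $1+\kappa\tilde NN'$. This contradicts $U=\emptyset$.

\step{Case 2: $T$ has rank three and $\Gamma=\mathrm{PGL}_2(q)$.} Work in the projective space of $\End V$, and let $a$ be the kernel point. If $a\in\Gamma$, then multiplication by some $\gamma\in\Gamma$ moves a point of the image to $a$. So $T\gamma T$ has rank two, and Case 1 applies.

Suppose that $a\notin\Gamma$. The image plane contains at most $q^2$ points of $\Gamma$, so at most $q^2$ lines through $a$ meet $\Gamma$. If $a$ is rational over $\mathbb F_q$, then it is singular, and there are $q^2+q-1$ such lines. If not, at most one line through $a$ contains two rational points, and there are at least $q^3-2q$ such lines. Both numbers exceed $q^2$.

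\step{Case 3: all other cases of rank at least three.} We show that $\det\circ\,T$ is a multiple of $\det$. The multiple is nonzero, since $T$ maps some member of $\Gamma$ into $\Gamma$. Then $T$ preserves or exchanges the two rulings of the quadric $\det=0$, so it is $x\mapsto AxB$ or $x\mapsto Ax^TB$. This contradicts $f\notin\sT$.

For $A_4,S_4,A_5$, let $C\le\Gamma$ be cyclic of order $m=3,4,5$, respectively. For $\mathrm{PSL}_2(q)$ and $\mathrm{PGL}_2(q)$, let $C$ be unipotent of order $m=q$. A line through $1$ is a commutative algebra and meets $\Gamma$ in a cyclic or unipotent subgroup. So the lines with exactly $m$ points of $\Gamma$ are spanned by the cosets of the conjugates of $C$. Call them \emph{long}. No line has more points of $\Gamma$ unless $\Gamma=\mathrm{PGL}_2(q)$, and in that case $T$ is invertible and permutes $\Gamma$. Hence $T$ maps each long line that misses its kernel onto a long line. It also maps the singular points of this line to singular points. For cyclic $C$ this is Lemma~\ref{lem:mobius}(a). For unipotent $C$ it holds because a M\"obius map that permutes $\mathbb F_q$ fixes $\infty$.

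Let $P$ be a singular point in the span of $C$. The points $P\beta$ with $\beta\in\Gamma$ lie on the line $\ell$ of matrices that have the same image as $P$. There are $4$, $6$, $12$ or $q+1$ of them. For cyclic $C$, the lines $\spn(C\beta)$ are pairwise equal or disjoint. For unipotent $C$, two distinct ones can meet only in their unique singular point. The kernel of $T$ is at most a point, so $\det\circ\,T$ vanishes at all but at most one of the points $P\beta$. Being quadratic, it vanishes on $\ell$. The conjugates of $C$ give at least three such lines in one ruling, and these determine the quadric.
\end{proof}

\begin{lemma}\label{lem:klein}
If $\Gamma=K_4$ and $f\in\G\setminus\sT$ is quaternary, then $\G$ copies.
\end{lemma}

\begin{proof}
Write $\Gamma=\{\gamma_g:g\in G\}$ with $\gamma_0=1$. This is a basis of $\End V$, and $\gamma_g\gamma_h=\chi_g(h)\gamma_h\gamma_g$. Contracting either wire with a basis element gives a multiple of a basis element. So $f=\sum_{g\in S}\lambda_g\gamma_g\otimes\gamma_{\pi(g)}$, with $\pi$ injective and all $\lambda_g\neq0$. By Lemma~\ref{lem:rank2}(b) we may assume that all flattenings have rank at least three. In particular $|S|\ge3$.

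Partition $S$ by the value $d=g+\pi(g)$. The flattening $x\mapsto\sum\lambda_g\gamma_gx\gamma_{\pi(g)}$ sends $\gamma_h$ to $\sum_dc_d(h)\gamma_h\gamma_d$. Here $c_d$ is a combination, with nonzero coefficients, of the characters $\chi_g$ with $g$ in the class $d$. The functions $c_d$ must have disjoint supports. So if there are several classes, they are the two cosets of a subgroup $\{0,a\}$, and their functions are supported on $\chi_a=1$ and $\chi_a=-1$. Now replace each $\gamma_{\pi(g)}$ by its adjugate. Up to invertible maps on the legs, this exchanges legs $3$ and $4$. It changes the relative sign in exactly one class, so the two functions now have the same support. The third flattening then has rank at most two, a contradiction.

Hence $g+\pi(g)$ is constant on $S$. After exchanging legs $3$ and $4$, so is $g+\tau\pi(g)$. Since $|S|\ge3$, transposition acts trivially on $G$. Each $\gamma_g$ is then symmetric or antisymmetric, so $\Gamma$ is a Pauli group. Multiplying one leg by a member of $\Gamma$ makes $f$ Bell-diagonal, and Lemma~\ref{lem:bell} applies.
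\end{proof}

\begin{lemma}\label{lem:mono}
If $\Gamma\ne K_4$ is cyclic or dihedral and $f\in\G\setminus\sT$ is quaternary, then $\G$ copies.
\end{lemma}

\begin{proof}
The rotation subgroup of $\Gamma$ is closed under transposition. So in some self-dual basis it is $\{\diag(1,z):z\in\mu_m\}$. If $\Gamma$ is trivial, we choose an isotropic basis.

We may assume that $f$ is supported on even weights. For cyclic $\Gamma$ this holds for every quaternary member of $\G$. If $m\ge2$, it holds because flattenings map diagonal operators to diagonal operators. If $m=1$, apply Lemma~\ref{lem:loops}(a) to the part of odd weight. For dihedral $\Gamma$ we have $m\ge3$, so each flattening maps the diagonal operators, and also the antidiagonal ones, into one of these two spaces. Any two strings agree on some $x_j\oplus x_l$. Hence the support has constant parity, and we can flip one leg if necessary.

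The even strings form four complementary \emph{pairs}. The pair $\{0000,1111\}$ is \emph{outer}, and the other three are \emph{inner}. A flattening consists of two $2\times2$ blocks, each made of two pairs. The block that acts on diagonal operators satisfies Lemma~\ref{lem:mobius}(b). In an orthonormal basis it consists of the outer pair and any one inner pair. In an isotropic basis it consists of any two inner pairs. Thus, for every quaternary member of $\G$ of even support, the two values on a pair differ by a factor in $\mu_m$. The only possible exception is the outer pair in an isotropic basis.

We may also assume that the two outer values of $f$ are both zero or both nonzero. For dihedral $\Gamma$ this holds because flipping two legs makes the outer pair inner. Let $\Gamma$ be cyclic and the basis isotropic, and suppose for instance that $f(0000)\ne0=f(1111)$. The inner part of $f$ lies in the span of products of members of $\Gamma$. So Lemma~\ref{lem:nondeg}, applied to $e_0^{\otimes4}$, gives $g\in\G$ with $g(1111)\ne0$. If $g(0000)\neq0$, use $g$. Otherwise both $f$ and $g$ have a nonzero inner pair, since $U=\emptyset$. Arrange their outer blocks to be invertible, one upper and one lower triangular, and multiply them. Both outer values of the resulting signature are nonzero, so it is not in $\sT$.

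Let $s$ be the number of nonzero pairs of $f$.

\step{Case 1: $m$ is odd, or $m=2$ and $s=4$.} We make the two values on each pair equal, and then Lemma~\ref{lem:bell} applies. Applying $\diag(1,z_j)$ to the legs multiplies the four ratios by products $\prod z_j^{\pm1}$. Their exponents form a Hadamard matrix of order four, which is invertible modulo an odd $m$. If $m=2$ and $s=4$, then the relation $ab=cd$ shows that all the ratios constrained above are the same sign, which we can remove on one leg. In an isotropic basis, the outer ratio is adjusted by rescaling the basis to $(ze_0,z^{-1}e_1)$.

\step{Case 2: $s\le2$.} Choose a flattening in which one block is zero. The other block is invertible because $f\notin\sT$. Apply Lemma~\ref{lem:rank2}(a).

\step{Case 3: $m$ is even and $s=3$.} Let $\pi_1,\pi_2,\pi_3\ne0$ be the products of the two values on the nonzero pairs. For each $\{j,l,n\}=\{1,2,3\}$ there is a flattening $T$ with a block $M=\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]$ of determinant $\pm(\pi_j-\pi_l)$ and a monomial block $B$ of determinant $\pm\pi_n$. When $T$ is written as an operator in an isotropic basis, the outer pair is off the diagonal. So $\zeta=-a/d\in\mu_m$ in both kinds of basis.

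Let $J=\diag(1,\zeta)\otimes1$. The block of $JTJ$ that corresponds to $M$ is $(a/d)\operatorname{adj}M$, so $JTJT$ is diagonal. Its four diagonal entries form a $2\times2$ matrix of determinant $\pm\zeta^2((\det M)^2-(\det B)^2)$. If this is nonzero, Lemma~\ref{lem:rank2}(a) applies. Otherwise $(\pi_j-\pi_l)^2=\pi_n^2$ for all three choices. Then at least two of the three numbers $\pi_j-\pi_l-\pi_n$ vanish, and their sum shows that some $\pi_j$ is zero, a contradiction.

\step{Case 4: $m\ge4$ is even and $s=4$.} Take a flattening $T$. If both blocks are singular, then each of $L,L'$ is spanned by a diagonal member of $\Gamma$ and an invertible antidiagonal operator, so Lemma~\ref{lem:rank2}(b) applies. If exactly one block $B$ is singular, then the blocks of $T^\infty$ are the identity and a multiple of $B$. This leads to Case 2 or Case 3.

Finally let $T$ be invertible. For $z\in\mu_m$, let $S_z$ be the swap composed with $\diag(1,z)\otimes\diag(1,z^{-1})$. Then $TS_zT^{-1}$ is the identity on the block $\{00,11\}$. Its other block is invertible, with diagonal entries $\pm(\alpha z+\beta z^{-1})$, where $\alpha\beta\ne0$ because the blocks of $T$ have no zero entries. Since $m>2$, these entries are nonzero for some $z$. This again leads to Case 2 or Case 3.
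\end{proof}

\subsection{Signatures of higher arity}\label{sub:high}

We keep the assumption $U=\emptyset$. Let $f\in\G\setminus\sT$ have least arity. If all its loops vanish, then it is a generalized equality by Lemma~\ref{lem:loops}, and $\G$ copies. Otherwise its arity is an even number $2n$. In view of Section~\ref{sub:four}, we assume that $n\ge3$ and that some loop of $f$ is nonzero.

A \emph{block} now means a pair of legs carrying a member of $\Gamma$, and a \emph{pairing} is a tensor product of blocks. Every nonzero member of $\G$ of arity less than $2n$ is a pairing. For a block $b$ on two legs of $g$, let $g/b$ be the contraction of these legs through $b^{-1}$, so that $b/b=2$. If $g$ is a pairing and the two legs lie in different blocks of $g$, we say that they are \emph{spliced} in $g$. Then $g/b$ is nonzero and arises by merging those two blocks. We will use the following observation several times:
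\begin{equation}\label{eq:splice}
\text{if two legs are spliced in some $f/b$, then the flattening of $f$ at these legs has rank four.}
\end{equation}
A pairing $M$ on all the legs of $f$ is \emph{stable at} its block $b$ if $f/b$ is a nonzero multiple of $M\setminus b$. It is \emph{stable} if it is stable at all its blocks.

\begin{lemma}\label{lem:line}
Let $Q_0,Q_1,Q_2$ be linearly dependent pairings on four legs, no two of them proportional. Then either they have the same matching and a common block, or they have three different matchings. In the second case, if $Q_0=bb'$, then each $Q_j/b$ is a multiple of $b'$.
\end{lemma}

\begin{proof}
A flattening of a pairing has rank one or four. So if two of the matchings agree, all three agree, and the three tensors of rank one share a factor. Otherwise flatten along the matching of $Q_0$ and change bases so that $Q_1=1$ and $Q_2=(A\otimes B)S$, where $S$ is the swap. A multiple of $Q_2$ fixes a hyperplane pointwise, and so does a multiple of $Q_2^2=AB\otimes BA$. This forces $AB$ to be scalar. After another change of basis we have $Q_2=S$ and $Q_0=1-S$. Both blocks of $Q_0$ are then the antisymmetric form, which all three operators preserve up to a scalar.
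\end{proof}

\begin{lemma}\label{lem:stable}
There is a stable pairing.
\end{lemma}

\begin{proof}
\step{Claim 1:} Let $M$ be stable at a set $I$ of at least two blocks, but not at the block $c$. Then $|I|=2$, and $f/c$ arises from $M\setminus c$ by replacing the blocks of $I$ with two blocks that match the same four legs differently.

We have $(f/c)/b=M\setminus\{b,c\}$ for $b\in I$. If the legs of some $b\in I$ formed a block of $f/c$, then $f/c$ would agree with $M\setminus c$ elsewhere. Contracting a second member of $I$ would show that it agrees on these legs too. So every $b\in I$ is spliced in $f/c$. But all blocks of $M\setminus\{b,c\}$ except one are blocks of $f/c$. This proves the claim.

\medskip
Choose a block $e$ with $f/e=b_2\cdots b_n\ne0$. Every $f/b_j$ is nonzero. If $e$ is spliced in no $f/b_j$, then all the $f/b_j$ have the same block $b_1$ on the legs of $e$, and $b_1\cdots b_n$ is stable at $n-1$ blocks. Otherwise, say $f/b_2=cc'b_4\cdots b_n$, where $cc'/e=b_3$. For $j\ge4$, the block $b_3$ is not a block of $f/b_j$, since it would survive in $(f/b_j)/b_2$. Contraction with $e$ creates at most one new block, so $b_2$ is a block of $f/b_j$. Hence $b_2cc'b_4\cdots b_n$ is stable at $n-2$ blocks. For $n\ge5$ we are now done by Claim 1.

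\step{Claim 2:} The lemma holds for $n=4$.

Let $bb'cc'$ be stable at $b$ and $b'$, but not at $c$. By Claim 1, $f/c=c'dd'$, where $dd'$ rematches the legs of $bb'$. Since $(f/c')/c=dd'$, Claim 1 also gives $f/c'=cdd'$. So $cc'dd'$ is stable at $c$ and $c'$. If it is not stable, then in the same way $f/d=d'gg'$ and $f/d'=dgg'$, where $gg'$ rematches the legs of $cc'$.

Let $Q$ be the loop of $f$ that joins the common leg of $c',g'$ to the common leg of $b',d'$. Three legs of $Q$ come from $cc'$ and three from $bb'$. The pairings $Q/b$, $Q/d$ and $Q/c$ contain the blocks $c$, $g$ and $d$, respectively. If $Q$ had a block within the first three legs, this block would be both $c$ and $g$. So $Q$ matches the two triples bijectively. But then the legs of $c$ correspond both to those of $b$ and to those of $d$, a contradiction.

\step{Claim 3:} The lemma holds for $n=3$.

By Claim 1 and the paragraph after it, we may assume that there are blocks with $f/e=bb'$ and $f/b=cc'$, where $e$ is spliced in $cc'$. We show that $bcc'$ is stable. Regard the legs of $e,b,b'$ as wires $1,2,3$, and let $f(x,y,z)$ be the result of closing them through $x,y,z\in\End V$. After multiplying legs by members of $\Gamma$,
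\[
f(1,y,z)=\tr(y)\tr(z),\qquad f(x,1,z)=2\tr(xz).
\]

\emph{Suppose that $\Gamma$ has an element of order at least three.} Let $\mathbb A$ be the span of $1$ and all such elements. For such an element $x$, apply Lemma~\ref{lem:line} to $f(x^j,\cdot,\cdot)$ with $j=0,1,2$. Their values at $y=1$ are pairwise non-proportional, so they share their block on wire $2$. Thus $f(x,y,z)=\tr(y)\tr(xz)$ for all $x\in\mathbb A$. If $\Gamma$ is primitive, then $\mathbb A=\End V$ and we are done.

Otherwise $\mathbb A$ is the diagonal algebra. Let $y\in\Gamma$ have order at least three, so that $\tr y\neq0$. Wire $1$ is spliced in each of the pairings $f(\cdot,y^j,\cdot)$ with $j=0,\pm1$, and their values at $x=1$ are proportional. This excludes both alternatives of Lemma~\ref{lem:line}, so the pairings are proportional. Hence $f(x,y,z)=\tr(y)\tr(xz)$ for all $y\in\mathbb A$. By \eqref{eq:splice}, wire $2$ is a block of $f/c$ and of $f/c'$. This block lies in $\Gamma$ and has a nonzero scalar diagonal, so it is $1$, as required.

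\emph{Suppose that $\Gamma$ is $K_4$ or has order two.} Let $S$ be the support of $f$ on $\Gamma^3$. Distinct members of $\Gamma$ are orthogonal for the trace form. So a slice of $S$, obtained by fixing one coordinate, is empty, a single point, or the graph of a bijection. The last case occurs exactly when the other two wires are spliced. The slice $x=1$ is $\{(1,1,1)\}$, and the slice $y=1$ is $\{(x,1,x)\}$. If $S$ has no other point, then wire $2$ is a block of $f/c$ and $f/c'$ by \eqref{eq:splice}. This block has nonzero trace, so it is $1$.

Otherwise some slice at $x\ne1$ has two points, so it contains a point $(x,y,z_y)$ for each $y\ne1$, with distinct $z_y$. The slice $z=z_y$ also contains $(z_y,1,z_y)$, so it has a point with first coordinate $1$. This forces $z_y=1$. Hence $\Gamma=\{1,\gamma\}$ and $S=\{(1,1,1),(\gamma,1,\gamma),(\gamma,\gamma,1)\}$.

To exclude this, let $W$ be the plane orthogonal to $1$ and $\gamma$. Let $\theta$ range over the four maps generated by $\tau$ and conjugation by $\gamma$. Let $Q_\theta$ be obtained by applying $\theta$ to wire $2$ and multiplying wires $1$ and $2$. Closing wire $3$ of $Q_\theta$ through $\gamma$ gives a nonzero multiple of $\gamma$. Closing it through $1$ gives a multiple of $1$. This multiple vanishes for exactly one $\theta$, because $f(x,y,1)=2\tr(x\theta_0(y))$ for some $\theta_0$. So one $Q_\theta$ is $\gamma\otimes\gamma$, and the other three have rank four.

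The component of $Q_\theta$ in $W\otimes W$ has the form $A'+\gamma\theta(A)$, where $A'$ and $A$ come from the slices $y=1$ and $x=\gamma$. It must be zero for one $\theta$ and invertible for the others. But if it is zero for $\theta$, then for $\tau\theta$ it equals $\gamma(\tau-1)\theta(A)$. This is singular, because $W$ contains a nonzero symmetric matrix.

\emph{Suppose that $\Gamma$ is trivial.} Use an isotropic basis, and number the legs so that $c=12$, $c'=34$, $b=56$ and $e=23$. For $\{j,l\}\subseteq\{1,2,3,4\}$, let $[jl]$ be $1$ if $b$ is spliced in the loop $f/jl$, and $0$ otherwise. Let $\rho_j$ be the value of $f$ at the string whose zeros are $j,5,6$. Then $\rho_j+\rho_l$ is the entry $1100$ of $f/jl$. Since $f/b=2cc'$, this entry is $4[jl]$ for $jl\in\{12,34\}$ and $2[jl]$ for the other pairs. Summing over each of the three matchings gives, in $K$,
\begin{equation}\label{eq:count}
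2([12]+[34])=[13]+[24]=[14]+[23].
\end{equation}
We know that $[23]=0$. If $[14]=0$, then $[12]=[34]=0$, so $bcc'$ is stable. Otherwise $[12]=[34]=1$, and by symmetry we may assume $[24]=0$.

Let $g_{jl}$ be the value of $f$ at the string whose ones are $j,l,6$, minus its value at the string whose ones are $j,l,5$. Let $\{j,l,u,v\}=\{1,2,3,4\}$. The sum $g_{ju}+g_{lu}$ is a difference of two entries of $f/jl$. It is zero if $[jl]=0$. If $[jl]=1$, it is nonzero and changes sign when $u$ is replaced by $v$. From $[23]=[24]=0$ we get $g_{13}=-g_{12}=g_{14}$ and $g_{23}=-g_{34}=g_{24}$. So $g_{13}+g_{23}=g_{14}+g_{24}$, which contradicts $[12]=1$.
\end{proof}

\begin{lemma}\label{lem:Pi}
The clone $\G$ contains $\Pi$ for some orthonormal basis.
\end{lemma}

\begin{proof}
It suffices to find $\sum_Pc_PP^{\otimes4}\in\G$, summed over a Pauli group with all $c_P\ne0$, since its idempotent power is a multiple of $\Pi$.

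Let $\SL$ be the space of traceless operators, with the form $\tr(xy)/2$. After multiplying legs by members of $\Gamma$, Lemma~\ref{lem:stable} gives
\[
f=1^{\otimes n}+r,\qquad 0\ne r\in\SL^{\otimes n}.
\]
Let $\Theta$ be the group generated by $\tau$ and the conjugations by $\Gamma$. Applying a member of $\Theta$ to a wire preserves this form of $f$. The swap is $(1\otimes1+\X\otimes\X+\Y\otimes\Y+\Z\otimes\Z)/2$. So for $0\ne s\in\SL\otimes\SL\cong\End\SL$ we have:
\begin{enumerate}
\item[(i)] if $1\otimes1+s$ is a pairing, then $s\in\Theta$;
\item[(ii)] if $s$ is a pairing, then it is a tensor product of two involutions of $\Gamma$.
\end{enumerate}
A \emph{join} $J$ applies members of $\Theta$ to two wires and multiplies them. The signature $J(f)=1^{\otimes(n-1)}+J(r)$ is a pairing. Closing any of its $n-2$ untouched wires gives $2\cdot1^{\otimes(n-2)}$.

\step{Claim 1:} Some join has $J(r)\ne0$.

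Otherwise every contraction through a member of $\Gamma$ between different wires kills $r$, and so does every loop. By Lemma~\ref{lem:loops}, $r=a\,e_0^{\otimes2n}+b\,e_1^{\otimes2n}$. If, say, $a\ne0$, then $\langle e_0,\gamma e_0\rangle=0$ for all $\gamma\in\Gamma$, so $\Gamma$ is triangular. It is in fact diagonal, since otherwise some $\gamma\gamma^T$ would be a nontrivial unipotent element.

By Lemma~\ref{lem:nondeg}, take $g\in\G$ with $\langle r,g\rangle\ne0$. Join $f$ and $g$ along all legs except those of wire $1$. The result is $1\otimes B+e_0e_0\otimes B_0+e_1e_1\otimes B_1$, with $B_0,B_1$ not both zero. It is a pairing whose flattening has rank at most three, hence rank one. Its first block is not diagonal, a contradiction.

\step{Claim 2:} The lemma holds for $n\ge4$.

Argue as in Claim 1 of Lemma~\ref{lem:stable}. If $J(r)\ne0$, then $n=4$ and $J(r)=1\otimes s$ with $s\in\Theta$. In particular, for every join the commutator of the two joined wires kills $r$. The commutator is an isomorphism $\bigwedge^2\SL\to\SL$. So $r$ is a symmetric tensor, and it remains symmetric when $\theta\in\Theta$ is applied to one wire. Therefore $\theta$ has the same effect on $r$ whichever wire it is applied to.

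Taking $\theta=\tau$ gives $r=\kappa\Y^{\otimes4}+\rho$, where $\rho\in W^{\otimes4}$ and $W=\spn(\X,\Z)$. We may assume that the plain join is nonzero. Then $s=\kappa\Y\otimes\Y+\rho'$, where $\rho'$ is a trace of $\rho$. As $s$ is invertible, $\kappa\ne0$, $\rho'$ is invertible, and $r$ has full rank on each wire. Moving two members of $\Theta$ to different wires now shows that they commute. So they preserve $W$.

Suppose that $\Gamma$ contains some $\gamma\notin\{1,\Y\}$. Then $\gamma$ acts on $W$ as an orthogonal map other than $\pm1$, with distinct eigenvalues. Its eigenvectors $w,w'$ are orthogonal or both isotropic. Since $\gamma$ has the same effect on each wire, $\rho=\alpha w^{\otimes4}+\beta w'^{\otimes4}$. Since $\rho'$ is invertible, $\alpha\beta\ne0$ and $w,w'$ are orthogonal. They are then $\X$ and $\Z$ for a suitable orthonormal basis, and $f$ has the required form.

Otherwise $s=\pm\Y\otimes\Y\pm(\X\otimes\X+\Z\otimes\Z)$, and applying $\Theta$ to one wire makes both signs positive. Then $\rho-\X^{\otimes4}-\Z^{\otimes4}$ is symmetric and traceless, so it is a combination of $e_0^{\otimes8}$ and $e_1^{\otimes8}$. In an isotropic basis, $\Pi/2$ is the indicator of an extended Hamming code. Its words consist of four pairs, either all in $\{00,11\}$ with an even number of $11$, or all in $\{01,10\}$ with an even number of $10$. So $f/2$ is this indicator, except that it has some values $a,b$ at $0^8,1^8$.

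Join two copies of $f/2$ along the six legs of wires $2,3,4$, in order. Counting codewords shows that the result is a diagonal operator with entries $(3+ab,4,4,3+ab)$. If a leg of wire $3$ is first exchanged with a leg of wire $4$ in one copy, the entries are $(1+ab,2,2,1+ab)$. Both results are pairings, so $ab\in\{1,-7\}\cap\{1,-3\}=\{1\}$. Rescaling the isotropic basis makes $a=b=1$, and then $f=\Pi$.

\step{Claim 3:} If $n=3$, then $\Gamma$ is $K_4$ or $A_4$, and the flattening of $f$ at some wire has rank four.

Write $r(x)$ for the result of closing a given wire of $r$ through $x$.

Suppose that $\Gamma$ has elements of order at least three, and define $\mathbb A$ as before. Assume first that $r(x)=0$ for one such element at one wire. By \eqref{eq:splice} this wire is never spliced. By (i), $r(y)=0$ for all such elements $y$ at the other two wires, and then at all three. So $r\in(\mathbb A^\perp)^{\otimes3}$. For primitive $\Gamma$ this gives $r=0$. Otherwise $\mathbb A^\perp$ is the antidiagonal plane, and each join has the form $J(f)=1\otimes(1+w)$ with $w\in\mathbb A^\perp$. Since $1+w\in\Gamma$ is monomial, $w=0$. This contradicts Claim 1.

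Hence $r(x)\neq0$ for every such $x$ at every wire. By (i) and \eqref{eq:splice}, the flattening at each wire has rank four. An element $x$ of order at least four would give four pairwise non-proportional pairings in one two-dimensional space. Two of them, and hence all, would have the same matching. But $1$ and $x$ give different matchings. So $\Gamma$ is cyclic of order three, $S_3$ or $A_4$.

Write an element of order three as $1+w$ with $w\in\SL$. Its inverse is proportional to $1-w$, so (i) gives $-1\in\Theta$. Comparing determinants, $-\tau$ is conjugation by a member of $\Gamma$, so $|\Gamma|$ is even. Suppose that $\Gamma=S_3$. Its three involutions are linearly dependent. By (ii), their images under $r$ at wire $1$ share a factor $\gamma$, say on wire $2$. Closing wire $2$ through $\gamma$ then gives a tensor of rank at least two, contrary to (ii). So $\Gamma=A_4$.

Now suppose that all elements of $\Gamma$ have order at most two. Let $J$ join wires $1$ and $2$, with $J(r)\neq0$. Only the identity of $\Gamma$ has nonzero trace, so wire $3$ is spliced in $J(f)$, and its flattening has rank four. If $\Gamma$ is trivial, this contradicts \eqref{eq:count}, in which now $[12]=[34]=0$. If $\Gamma=\{1,\gamma\}$, then (ii) gives $r=c\,\gamma^{\otimes3}+r'$, where $c\ne0$ and $r'$ is orthogonal to $\gamma$ on every wire. Closing the product of wires $1$ and $2$ then gives an operator with nonzero components on both $1$ and $\gamma$. It is not in $\Gamma$, a contradiction. So $\Gamma=K_4$, and Claim 3 is proved.

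\medskip
For $n=3$, the three involutions of $\Gamma$ therefore form an orthogonal basis of $\SL$. By (ii) at all three wires and Claim 3,
\[
f=\sum_{\gamma\in K_4}c_\gamma\,\gamma\otimes\pi(\gamma)\otimes\pi'(\gamma)
\]
with permutations $\pi,\pi'$ and all $c_\gamma\ne0$. If $\tau$ exchanged two involutions, then joining two copies along wire $2$, and along wire $3$ with a transposition, would give a flattening of rank two. So $K_4$ is a Pauli group. Join two copies of $f$ along wire $3$, and join two copies of the result along their copies of wire $2$. This gives $\sum c'_\gamma\gamma^{\otimes4}$ with all $c'_\gamma\ne0$.
\end{proof}

Theorem~\ref{thm:char} follows from Lemma~\ref{lem:unary} when $U\ne\emptyset$, and from Lemmas~\ref{lem:prim}, \ref{lem:klein}, \ref{lem:mono} and~\ref{lem:Pi} when $U=\emptyset$.

\section{Hardness result}\label{sec:hard}

We use Faben's theorem~\cite{Faben}: if a Boolean relation $R$ is not affine and $p$ is odd, then counting modulo $p$ the solutions of a system of $R$-constraints is $\#_p$P-hard. The proof of Theorem~\ref{thm:hard} has three parts. We first show that non-affine supports account for all hardness in weighted Boolean \#CSP; for prime fields this dichotomy is due to Guo, Huang, Lu and Xia~\cite{GHLX}. We then apply this to $D$, and finally treat $\Pi$.

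For a balanced set $\F$, let $\G(\F)$ consist of the zero signatures and the tensor factors of the nonzero members of $\langle\F\rangle$. This is a clone that satisfies the hypotheses of Theorem~\ref{thm:char}. It is balanced because, if all signatures of $\F$ have half weight, a factor with a heavy string has a cofactor with a light string, and conversely.

Call a set of functions \emph{closed} if it contains the unary functions $\delta_a$ and is closed under scalars, products, permuting and identifying variables, and summing out variables. By taking powers, it contains the support of each member and the inverse of each member on its support.

\begin{lemma}\label{lem:csp}
Let $\cW$ be a closed set of Boolean functions, defined up to scalars over one finite field. If all its nonzero members have affine support, then $\cW\subseteq\sA$ or $\cW\subseteq\sP$.
\end{lemma}

\begin{proof}
Suppose that $\cW$ has a nowhere-zero binary function $M$ with cross-ratio $\rho=M_{00}M_{11}/(M_{01}M_{10})\ne1$. Dividing by its pinnings gives $M(x,y)=\rho^{xy}$. This invertible matrix permutes the finitely many unary directions in $\cW$, so the preimage $(1,-1)$ of $\delta_1$ lies in $\cW$. The function $\sum_y(-1)^y\rho^{(x+x')y}=1-\rho^{x+x'}$ has affine support, so $\rho=-1$. Thus every cross-ratio is $\pm1$. If $(1,t)\in\cW$ with $t\ne0,\pm1$, then $1+(-1)^{x+x'}t$ lies in $\cW$ and has cross-ratio $(1+t)^2/(1-t)^2$. This forces $t^2=-1$.

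Let $g(x,y)\in\cW$ be nowhere zero, where $y$ is a single variable. The ratio $r(x)=g(x,1)/g(x,0)$ takes values in $\mu_4$. For each value $s$ of $r$, the function $\sum_yg(x,y)(-1/s)^y$ has support $\{r\ne s\}$. This set is a proper affine subspace or is empty. So $r$ is constant, or it takes two values on complementary hyperplanes. In the second case the quotient of the two values is a cross-ratio, hence $-1$. Thus $r=\ii^c(-1)^{\ell(x)}$ with $\ell$ linear, and $g\in\sA$ by induction. Summing out dependent variables extends this to all of $\cW$.

Now suppose that all cross-ratios are $1$. Then every member is a product of unary functions on its support. If $\cW\not\subseteq\sP$, then some support has a variable that depends on at least two free variables. Pinning and summing gives a relation $x\oplus y\oplus z=c$. For a unary member $u=(1,t)$ with $t\ne0$, the function $u(x\oplus y\oplus c)$ has cross-ratio $t^{\pm2}$. So $t=\pm1$, and $\cW\subseteq\sA$.
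\end{proof}

\begin{lemma}\label{lem:D}
Let $\F$ be balanced and suppose that $\G(\F)$ copies. Then $\F$ is globally affine or globally product-type in the basis of $D$, or $\Hol(\F)$ is $\#_p$P-hard.
\end{lemma}

\begin{proof}
We have $D\in\langle\F\rangle$ by Lemma~\ref{lem:read}(b). Given a directed network $N$, pass each edge through the first wire of a new copy of $D$, and leave the second wires open. This realizes the diagonal operator $\sum_xw_N(x)\bigotimes_eE_{x_e}$. A \#CSP instance with constraints $w_N$ is now simulated by turning each variable into a closed wire through its occurrences. We can also allow pinning: identify all variables pinned to $0$, do the same for $1$, and insert $E_0$ and $E_1$ once each by Lemma~\ref{lem:read}(a).

Let $\cW$ be the closed set generated by all the $w_N$. Each member is defined by finitely many networks. So if a nonzero member has non-affine support, then $\Hol(\F)$ is hard by Faben's theorem. Otherwise Lemma~\ref{lem:csp} applies.
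\end{proof}

\begin{lemma}\label{lem:bellaffine}
Let $\G$ be as in Theorem~\ref{thm:char}. Suppose that it contains $\Pi$ and the corresponding Pauli matrices, but does not copy. Then every member of even arity lies in $\sA$ in the corresponding orthonormal basis.
\end{lemma}

\begin{proof}
Write $P_g=\X^a\Z^b$ for $g=(a,b)\in G$, and identify $G$ with $\mathbb F_4=\{0,1,\omega,\omega^2\}$. Then $\Pi=\sum_gP_g^{\otimes4}$ and $\langle P_g,P_h\rangle=2\delta_g(h)$. Let $\cW$ be the set of functions $\varphi$ on powers of $G$ such that
\[
\sum_g\varphi(g)\bigotimes_j(P_{g_j}\otimes P_{g_j})\in\G .
\]
These signatures are diagonal operators, so $\cW$ is closed. By Lemma~\ref{lem:bell}, every nonzero unary member of $\cW$ is a multiple of some $\delta_a$, $\chi_a$ or $\sigma\chi_a$.

Expand $f\in\G$ of even arity as $\sum_g\tilde f(g)\bigotimes_jP_{g_j}$. Joining two such signatures $f,f'$ to copies of $\Pi$ shows that $\tilde f\tilde f'\in\cW$. Applied to the forms $\tr(xyz)$ and $\tr(yxz)$, this shows that $\cW$ contains the relation $g+h+l=0$ and the function $\chi_g(h)$.

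\step{Claim 1:} The support $S$ of a nonzero member of $\cW$ is an affine subspace over $\mathbb F_4$.

It suffices to show that $S$ contains the $\mathbb F_4$-line through any two of its points. After a translation these are $0$ and $v$. Pin the coordinates where $v$ is zero, and identify the coordinates where $v$ has equal values. If three coordinates remain, set the third equal to the sum of the other two. These conditions all hold on the line. If one coordinate remains, the support has two points, so it is $G$.

Otherwise $S\subseteq G^2$, and we replace it by $S\cap(S+v)$. Each fibre of $S$ has $0$, $1$ or $4$ points. So both projections are supports of members of $\cW$, and they equal $G$. If one fibre is full, then so is its translate by $v$, and hence $S=G^2$. Otherwise $S$ is the graph of a permutation that fixes $0$. It cannot have exactly two fixed points, so it is multiplication by a scalar, and $S$ is the line.

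\step{Claim 2:} On its support, every $\varphi\in\cW$ equals $c(-1)^q$, where $q$ is quadratic over $\mathbb F_2$ and its polar form satisfies $B(\omega u,\omega v)=B(u,v)$.

By Claim 1 we can sum out dependent variables and assume that the support is full. For a single variable $y$ we then have $\varphi(x,y)=\varphi(x,0)\sigma(y)^{j(x)}\chi_{\ell(x)}(y)$. The Fourier transform in $y$ lies in $\cW$. Its fibre over $x$ is $G$ if $j(x)=1$, and $\{\ell(x)\}$ if $j(x)=0$. So $j$ is constant by Claim 1. After multiplying by $\sigma(y)^j$, Claim 1 shows that $\ell$ is $\mathbb F_4$-affine. The form $\chi_g(h)$ is invariant under $\omega$, and it is the polar form of $\sigma$. The claim follows by induction.

\medskip
Now let $f\in\G$ be nonzero of even arity. Since $\tilde f^2\in\cW$, the support of $\tilde f$ is $\mathbb F_4$-affine. Multiplying the wires of $f$ by Pauli matrices translates $\tilde f$, up to a character. So $\Delta_v\tilde f\in\cW$ for each direction $v$ of the support. By Claim 2, the second differences of $\tilde f$ are $\pm1$, and its third differences are $(-1)^{C(u,v,w)}$ for a symmetric trilinear form $C$. This form is unchanged when two of its arguments are multiplied by $\omega$. Therefore
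\[
C(\omega u,v,w)=C(u,\omega^2v,w)=C(u,v,\omega w)=C(\omega^2u,v,w).
\]
As $\omega+\omega^2=1$, we get $C=0$. So $\tilde f\in\sA$ by \eqref{eq:diff}. The entry $(\X^a\Z^b)_{xy}$ is a function in $\sA$ of the four bits $a,b,x,y$. Hence $f\in\sA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We may assume that $\F=\F^\flat$. By hypothesis $\F$ is not contained in $\sT$, $\sM_{e_0}$ or $\sM_{e_1}$, and it is neither globally affine nor globally product-type. If $\G(\F)$ copies, apply Lemma~\ref{lem:D}. Otherwise $\Pi\in\langle\F\rangle$ by Theorem~\ref{thm:char} and Lemma~\ref{lem:read}(b).

Let $\F'=\F\cup\{\X,\Y,\Z\}$, which is balanced. As in~\cite{SC}, contracting $\Pi$ with one Pauli matrix produces three copies of it. So any network over $\F'$ can be rebuilt with at most two occurrences of each Pauli matrix, and $\Hol(\F')$ reduces to $\Hol(\F)$ by Lemma~\ref{lem:read}(a).

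Since $\G(\F)$ does not copy, it has no nonzero unary member by Lemma~\ref{lem:unary}. Taking loops and using Lemmas~\ref{lem:loops} and~\ref{lem:rank2}, it has no nonzero member of odd arity. If $\G(\F')$ did not copy, Lemma~\ref{lem:bellaffine} would give $\F\subseteq\sA$ in an orthonormal basis, and $\F$ would be globally affine. So $\G(\F')$ copies. Like its subset $\F$, the set $\F'$ is neither globally affine nor globally product-type. By Lemma~\ref{lem:D}, $\Hol(\F')$ is $\#_p$P-hard, and hence so is $\Hol(\F)$.
\end{proof}

\begin{remark}\label{rem:dec}
One can decide which side of the dichotomy applies. Membership in $\sT$ and $\sM_t$ is a finite test. The signatures $D$ and $\Pi$ in $\G(\F)$ are defined over $k$. So, up to scaling, the Pauli matrices above are defined over the extension of degree $6$, and every basis used in the proof is defined over the extension of degree $12$. It suffices to test these finitely many bases.

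Fix a basis. By \eqref{eq:diff}, $w_N\in\sA$ is a condition on quadruples of points in the support. Similarly, $w_N\in\sP$ says that the support is closed under ternary sum and majority, and that $w_N(x)w_N(y)w_N(z)=w_N(\operatorname{maj}(x,y,z))^2\,w_N(x\oplus y\oplus z)$ on the support. Given four assignments, label each vertex by its signature, the directions of its edge ends, and its four local strings. A multiset of labels comes from a network exactly when each four-bit pattern occurs on equally many heads and tails. These multisets form a monoid with a computable finite generating set. Each of the conditions is local or multiplicative, so it suffices to check them on the generators.
\end{remark}

\begin{remark}
The quaternary signature of Example~\ref{ex:eo} is Bell-diagonal and not in $\sT$, so it realizes $D$ by Lemmas~\ref{lem:bell} and~\ref{lem:read}. Every gadget built from it is invariant under rescaling the isotropic basis, so the basis of $D$ is isotropic. For two vertices joined by four edges, $w_N$ has six points in its support. By Lemma~\ref{lem:D}, counting the Eulerian orientations of a $4$-regular multigraph is therefore hard modulo every odd prime.
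\end{remark}

\end{document}
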